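\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\pd}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Inverse scattering with a single beam]{Fixed angle inverse scattering with a single beam in a homogeneous magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

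\begin{abstract}
We consider the recovery of the electric potential in the 3D Schr\"odinger equation with a non-zero homogeneous magnetic field, from the scattering of one beam. The beam travels along the field, comes from one side, and has an arbitrary fixed Landau state as its transverse profile. We prove that the amplitudes of the transmitted waves, as functions of the energy, determine every real, smooth and compactly supported potential. The same is true of the reflected waves. No smallness, symmetry or genericity condition is imposed, and the field may be arbitrarily weak. Moreover, if the wave is observed in an open set away from the scatterer, then an arbitrarily short interval of energies is enough.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the problem}
We write the points of $\R^3$ as $(x,s)$, with $x=(x_1,x_2)\in\R^2$ and $s\in\R$. Given $b>0$, we put $A(x):=\frac b2(-x_2,x_1)$ and introduce the self-adjoint operators
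\[
L:=(-i\nabla_x-A)^2\ \text{ in }L^2(\R^2),\qquad H_0:=L-\pd_s^2\ \text{ in }L^2(\R^3).
\]
The spectrum of $L$ consists of the Landau levels $\Lambda_n:=(2n+1)b$, $n\in\N:=\{0,1,\ldots\}$, see \cite{AHS}. The eigenspace $\cL_n:=\ker(L-\Lambda_n)$ has infinite dimension, and $\Pi_n$ is the orthogonal projection onto it. For $E$ in $\C_+:=\{\im E>0\}$, we let $k_n=k_n(E)$ be the square root of $E-\Lambda_n$ with positive imaginary part, and we extend $k_n$ to real $E$ by continuity.

Let $V\in C_0^\infty(\R^3,\R)$ be supported in the open ball $B$ of center $0$ and radius $R$, and set $H:=H_0+V$. We fix once and for all
\[
\nu\in\N\quad\text{and}\quad f\in\cL_\nu\setminus\{0\}.
\]
The simplest choice is $\nu=0$ and $f(x)=e^{-b|x|^2/4}$. At energy $E>\Lambda_\nu$, the incident beam $e^{ik_\nu s}f(x)$ gives rise to a wave $u=u(E)$ such that
\begin{equation}\label{pb}
\left\{
\begin{array}{ll}
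(H-E)u=0, & \text{in }\R^3,\\[2pt]
u=e^{ik_\nu s}f+\sum_{m\in\N}e^{\pm ik_ms}a_m^\pm(E), & \text{for }\pm s>R,
\end{array}
\right.
\end{equation}
with $a_m^\pm(E)\in\cL_m$. We call $a_m^+(E)$ the transmission amplitudes and $a_m^-(E)$ the reflection amplitudes. Only those with $\Lambda_m<E$ can be observed at infinity, as the other terms in \eqref{pb} decay exponentially. The question addressed in this paper is whether the observable amplitudes on one side of the scatterer determine $V$.

\subsection{Physical motivations}
A homogeneous magnetic field confines a charged particle across the field lines and leaves it free along them, so it acts as a waveguide without walls. System \eqref{pb} describes an electron beam that is guided in this way towards a specimen with electrostatic potential $V$. The problem is to find the three-dimensional structure of the specimen, with multiple scattering fully taken into account, by changing the energy only. The specimen is not tilted, and the beam is neither moved nor reshaped. The data depend on an outgoing transverse state and on the energy, that is, on three variables, as does $V$.

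\subsection{State of the art}
In the absence of a magnetic field, the whole scattering operator determines a short-range potential through its high-energy limit. This goes back to Faddeev and Berezanskii, and we refer to \cite{EW,En} for the time-dependent method and its extensions. That method was applied in \cite{Ar} to hydrogen-like systems in a homogeneous magnetic field. It uses a continuum of incident directions.

The fixed angle problem, in which there is a single incident wave at each energy, is formally determined and much less understood. For $b=0$, the zero potential is identified in \cite{BLM}, generic uniqueness is proved in \cite{St}, and small potentials are treated in \cite{BC}. The closest results to ours are those of Rakesh and Salo \cite{RS1,RS2}. By means of Carleman estimates, they show that a real potential in $C_0^\infty$ is determined by the far fields of two plane waves coming from opposite directions. They also show that one direction is enough for potentials that are almost symmetric under a reflection, or whose difference is horizontally controlled. This approach is extended in \cite{MPS} to compactly supported magnetic potentials in $\R^n$, with $2n$ incident directions. As far as we know, no published result gives uniqueness from one incident wave for general potentials in $C_0^\infty(\R^3,\R)$, with or without a homogeneous field.

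For waveguides with walls and for manifolds with cylindrical ends, uniqueness from the propagating modes at all energies is established in \cite{ERY,IKL}. In these works all modes are used as incident waves, and the evanescent ones are reached by analytic continuation in the energy. We use the same idea for the outgoing waves. Finally, the resolvent of $H$ is continued in \cite{BBR} to a Riemann surface branched over the Landau levels, in order to define resonances. We need two sheets of this surface at a time.

\subsection{Well-posedness}
We work in the space $\sX:=L^2_{\rm loc}(\R_s;L^2(\R^2))$. For $E\in\C_+$, $m\in\N$ and $g\in\cL_m$, we set
\begin{equation}\label{defU}
U_m^\pm(E)g:=e^{\pm ik_ms}g-(H-E)^{-1}\big(Ve^{\pm ik_ms}g\big)\in\sX,
\end{equation}
and we define
\begin{equation}\label{defa}
u(E):=U_\nu^+(E)f,\qquad
a_m^\pm(E):=\frac1{2ik_m}\int_\R e^{\mp ik_mt}\,\Pi_m\big(Vu(E)\big)(\cdot,t)\dd t.
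\end{equation}

\begin{theorem}\label{Th0}
The functions $u$ and $a_m^\pm$ are holomorphic in $\C_+$, where they satisfy \eqref{pb}. They extend meromorphically across each interval $(\Lambda_n,\Lambda_{n+1})$, $n\in\N$.
\end{theorem}

This statement is essentially contained in \cite[Section 2]{BBR}. We include the short proof because its formulas are needed later. For real $E>\Lambda_\nu$ outside a countable set, $u(E)$ and $a_m^\pm(E)$ are understood as the boundary values from $\C_+$.

\subsection{Non uniqueness}
A single beam cannot identify a local perturbation of the magnetic field together with the electric potential. Indeed, take $\nu=0$ and $f(x)=e^{-b|x|^2/4}$, and put
\[
A'(x,s):=\chi(|x|^2,s)(-x_2,x_1),\qquad V':=-2A\cdot A'-|A'|^2,
\]
with $\chi\in C_0^\infty(\R^2,\R)$. Since $\nabla_x\cdot A'=0$ and $A'\cdot\nabla_xf=0$, we have
\[
\big((-i\nabla_x-A-A')^2-\pd_s^2+V'-E\big)\big(e^{ik_0s}f\big)=0
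\]
for every $E$. Thus the pair $(A',V')$ produces no scattered wave, although the magnetic field of $A'$ is non-zero whenever $A'\neq0$. For this reason the magnetic field is assumed to be known.

\subsection{Main results}
Given two potentials $V_1$ and $V_2$, we mark the objects associated with $V_l$ by an additional index $l=1,2$. Our first result concerns measurements at infinity.

\begin{theorem}\label{Th1}
Let $b>0$, $\nu\in\N$ and $f\in\cL_\nu\setminus\{0\}$, and let $V_1,V_2\in C_0^\infty(\R^3,\R)$. Assume that for each $m\in\N$ there is a set $I_m\subset(\max(\Lambda_m,\Lambda_\nu),+\infty)$ of positive Lebesgue measure, such that
\begin{equation}\label{data}
a_{m,1}^+(E)=a_{m,2}^+(E),\quad E\in I_m.
\end{equation}
Then $V_1=V_2$. The same conclusion holds if \eqref{data} is assumed for the reflection amplitudes $a^-_{m,l}$ instead.
\end{theorem}

Unbounded energies are needed in Theorem \ref{Th1}, because the level $m$ propagates only above $\Lambda_m$. This is no longer so if the wave is measured at a finite distance.

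\begin{theorem}\label{Th2}
Let $b$, $\nu$ and $f$ be as in Theorem \ref{Th1}, and let $V_1,V_2\in C_0^\infty(B,\R)$. Let $\Omega$ be a non-empty open subset of $\R^3\setminus\overline B$, and let $I\subset(\Lambda_\nu,+\infty)$ have positive Lebesgue measure. If $u_1(E)=u_2(E)$ in $\Omega$ for all $E\in I$, then $V_1=V_2$.
\end{theorem}

\subsubsection{Comments}
The proof uses neither a Carleman estimate nor a beam from the opposite direction. It has three steps.

First, we continue the data once around the threshold $\Lambda_n$, for $n\neq\nu$. This produces a new incident wave, lying in the level $n$, which is scattered in the same way by both potentials. We have no control on its profile, which depends on the unknown potentials, but we show that it is non-trivial for infinitely many $n$.

Second, we describe these waves at high energy by geometric optics (GO) solutions. Their profiles turn out to be annihilated by one formal series of differential operators, whose leading symbol is $(\xi\cdot\nabla)^p\mu$, up to a constant factor. Here $\mu$ is the first non-zero longitudinal moment of $V_1-V_2$, and $p$ is its order.

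Third, we deduce from the analyticity of the Landau states that $\mu$ is locally polynomial along an analytic family of real or complex lines. This is incompatible with the compactness of its support.

The argument relies on the thresholds, so it does not settle the case $b=0$. It also requires $C^\infty$ potentials, and it gives no stability estimate.

\subsection{Outlines}
Section \ref{sec2} contains the proof of Theorem \ref{Th0} and the construction of the new incident waves. Their high-energy behavior is studied in Section \ref{sec3}. Section \ref{sec4}, which is independent of scattering theory, deals with formal series of differential operators. Theorems \ref{Th1} and \ref{Th2} are proved in Section \ref{sec5}.

\section{Analysis of the forward problem}\label{sec2}

We shall often use the fact that the distribution solutions of a linear elliptic equation $Pv=0$, with complex-valued real-analytic coefficients, are real-analytic, see \cite[Theorem 8.6.1]{Ho}. In particular, each $g\in\cL_m$ is real-analytic in $\R^2$. Moreover, interior elliptic estimates give
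\begin{equation}\label{ell}
\|g\|_{C^j(\{|x|\le R\})}\le C_{j,m}\|g\|_{L^2(\R^2)},\quad g\in\cL_m,\ j\in\N.
\end{equation}

\subsection{Continuation of the free resolvent}
For $k\in\C\setminus\{0\}$, let $r(k)$ be the integral operator in the variable $s$ with kernel $-(2ik)^{-1}e^{ik|s-t|}$. Separation of variables gives
\begin{equation}\label{R0}
(H_0-E)^{-1}=\sum_{m\in\N}\Pi_m\otimes r(k_m),\quad E\in\C_+.
\end{equation}
Consider the set
\[
Z:=\big\{\kappa\in\C\setminus\{0\};\ \kappa^2\notin(-\infty,-2b]\cup[2b,+\infty)\big\}.
\]
It is open, connected, and invariant under $\kappa\mapsto-\kappa$. It contains the open first quadrant, which we denote by $Z_+$.

Fix $n\in\N$ and write $E=\Lambda_n+\kappa^2$. For $\kappa\in Z$, the energy $E$ lies in the slit plane $\C\setminus\big((-\infty,\Lambda_n-2b]\cup[\Lambda_n+2b,+\infty)\big)$. This domain is simply connected and contains no Landau level other than $\Lambda_n$. Hence each $k_m$, $m\neq n$, extends from $Z_+$ to a non-vanishing, holomorphic and \emph{even} function of $\kappa\in Z$, whereas $k_n=\kappa$. We put $\Pi_{>n}:=\sum_{m>n}\Pi_m$ and
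\begin{equation}\label{Gn}
G_n(\kappa):=\Pi_n\otimes r(\kappa)+\sum_{m<n}\Pi_m\otimes r(k_m)+(H_0-E)^{-1}\Pi_{>n},\quad\kappa\in Z.
\end{equation}
The last term makes sense because the part of $H_0$ in the range of $\Pi_{>n}$ has spectrum $[\Lambda_{n+1},+\infty)$. The operator $G_n(\kappa):L^2(B)\to\sX$ is holomorphic in $\kappa\in Z$. It agrees with \eqref{R0} on $Z_+$, and $(H_0-E)G_n(\kappa)F=F$ for all $F\in L^2(B)$.

\subsection{Proof of Theorem \ref{Th0}}
Let $E\in\C_+$. By the resolvent identity, $U_m^\pm(E)g$ solves the equation
\begin{equation}\label{LS}
w=e^{\pm ik_ms}g-(H_0-E)^{-1}Vw,\quad w\in\sX.
\end{equation}
It is the only solution, since the difference of two solutions lies in $\ker(H-E)=\{0\}$. Now \eqref{pb} follows from \eqref{R0} and \eqref{LS}, and the holomorphy is clear from \eqref{defU}--\eqref{defa}.

By interior elliptic estimates and Rellich's theorem, $VG_n(\kappa)$ is compact in $L^2(B)$. For $\kappa\in Z_+$, the operator $1+VG_n(\kappa)$ has the inverse $1-V(H-E)^{-1}$. The analytic Fredholm theorem then shows that
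\[
v(\kappa):=e^{ik_\nu s}f-G_n(\kappa)\big(1+VG_n(\kappa)\big)^{-1}\big(Ve^{ik_\nu s}f\big)
\]
is meromorphic in $Z$. Away from the poles, it satisfies
\begin{equation}\label{LSv}
v(\kappa)=e^{ik_\nu s}f-G_n(\kappa)Vv(\kappa),
\end{equation}
so $v(\kappa)=u(\Lambda_n+\kappa^2)$ on $Z_+$. The interval $(\Lambda_n,\Lambda_{n+1})$ corresponds to $\kappa\in(0,\sqrt{2b})\subset Z$. This gives the continuation of $u$, and that of $a_m^\pm$ follows from \eqref{defa}. \qed

\subsection{New incident waves}
From now on, $V_1$ and $V_2$ are supported in $B$. We shall see in Section \ref{sec5} that the hypotheses of both main theorems imply
\begin{equation}\label{same}
u_1(E)=u_2(E)\ \text{ in }\{|s|>R\},\quad E\in\C_+.
\end{equation}
For fixed $n$, $\kappa\in Z_+$ and $E=\Lambda_n+\kappa^2$, we put $h:=(2i\kappa)^{-1}$. We also define four bounded operators in $\cL_n$ by
\begin{equation}\label{defM}
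M^{\pm,\epsilon}g:=\int_\R e^{\mp i\kappa t}\,\Pi_n\big(V_1U_{n,1}^{\epsilon}(E)g\big)(\cdot,t)\dd t,\quad\epsilon\in\{+,-\}.
\end{equation}

\begin{proposition}\label{prop-new}
Assume \eqref{same} and let $n\neq\nu$. For every $\kappa\in Z_+$ outside a countable set, there exist $g^+,g^-\in\cL_n$, depending on $\kappa$, such that
\begin{equation}\label{common}
U_{n,1}^+g^++U_{n,1}^-g^-=U_{n,2}^+g^++U_{n,2}^-g^-\ \text{ in }\{|s|>R\},
\end{equation}
and
\begin{equation}\label{system}
g^\pm+h\big(M^{\pm,+}g^++M^{\pm,-}g^-\big)=-a_{n,1}^\pm.
\end{equation}
\end{proposition}

\begin{proof}
Since $Z$ is connected, \eqref{same} yields $v_1=v_2$ in $\{|s|>R\}$, as meromorphic functions on $Z$. Take $\kappa\in Z_+$ such that both operators $1+V_lG_n(-\kappa)$ are invertible, and set
\begin{equation}\label{defg}
g_l^\pm:=-h\int_\R e^{\mp i\kappa t}\,\Pi_n\big(V_lv_l(-\kappa)\big)(\cdot,t)\dd t,\quad l=1,2.
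\end{equation}
The kernel of $r(-\kappa)$ is $he^{-i\kappa|s-t|}$, and $\Pi_nf=0$. Thus \eqref{LSv} gives
\[
\Pi_nv_l(-\kappa)=e^{\pm i\kappa s}g_l^\pm\quad\text{for }\mp s>R.
\]
Consequently $g_1^\pm=g_2^\pm$, and we call this vector $g^\pm$.

All the terms of \eqref{Gn} but the first are even in $\kappa$, and so is $e^{ik_\nu s}f$. Moreover, $r(-\kappa)-r(\kappa)$ has the kernel $h\big(e^{i\kappa(s-t)}+e^{-i\kappa(s-t)}\big)$. Subtracting the equations \eqref{LSv} at $-\kappa$ and at $\kappa$, we find that $w_l:=v_l(-\kappa)-v_l(\kappa)$ obeys
\[
w_l=e^{i\kappa s}g^++e^{-i\kappa s}g^--(H_0-E)^{-1}V_lw_l.
\]
The uniqueness in \eqref{LS} shows that $w_l=U_{n,l}^+g^++U_{n,l}^-g^-$, and \eqref{common} follows. Finally, we obtain \eqref{system} by inserting $v_1(-\kappa)=u_1(E)+w_1$ in \eqref{defg}.
\end{proof}

\section{GO solutions}\label{sec3}

In this section we expand the waves of Proposition \ref{prop-new} in powers of $h$. It is important for us that the coefficients are given by differential operators which do not depend on the Landau level.

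\subsection{Transport equations}
We define differential operators $T_j(s)$ in the variable $x$, by $T_0:=1$ and
\begin{equation}\label{transport}
T_{j+1}(s):=\int_{-\infty}^s\big([L,T_j(t)]+V(\cdot,t)T_j(t)-T_j''(t)\big)\dd t,\quad j\in\N,
\end{equation}
where primes denote derivatives of the coefficients in the longitudinal variable. For $j\ge1$, the coefficients of $T_j$ are smooth in $(x,s)$. They vanish if $|x|\ge R$ or $s\le-R$, and they are polynomial in $s$ for $s\ge R$.

For $P=\sum_{|\alpha|\le j}c_\alpha(x)\pd_x^\alpha$, we write $\sigma_j(P):=\sum_{|\alpha|=j}c_\alpha(x)\xi^\alpha$. Since $L+\Delta_x$ is of order one, $[L,P]$ has order at most $j+1$, and
\begin{equation}\label{comm}
\sigma_{j+1}([L,P])=-2\,\xi\cdot\nabla_x\sigma_j(P).
\end{equation}
The operator $T_1(s)$ is the multiplication by $\int_{-\infty}^sV(\cdot,t)\dd t$. By induction, $T_{j+1}(s)$ has order at most $j$, and
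\begin{equation}\label{symbol}
\sigma_j\big(T_{j+1}(s)\big)=\frac{(-2)^j}{j!}(\xi\cdot\nabla_x)^j\int_{-\infty}^s(s-t)^jV(x,t)\dd t.
\end{equation}
Indeed, for $j\ge1$ only the commutator in \eqref{transport} contributes to the top order.

\subsection{Building GO solutions}

\begin{lemma}\label{lem-GO}
Let $m,N\in\N$. Let $k\in\C$ satisfy $\re k\ge1$ and $1/2\le\im k\le2$, and put $E:=\Lambda_m+k^2$. Then we have
\[
\Big\|U_m^+(E)g-e^{iks}\sum_{j=0}^N(2ik)^{-j}T_jg\Big\|_{L^2(\R^3)}\le C|k|^{-N-1}\|g\|_{L^2(\R^2)},\quad g\in\cL_m,
\]
with $C$ independent of $k$ and $g$.
\end{lemma}

\begin{proof}
Set $\cP:=L-\Lambda_m+V-\pd_s^2$. As $(L-\Lambda_m)T_jg=[L,T_j]g$, the recursion \eqref{transport} gives
\begin{equation}\label{rec}
\cP(T_jg)=\pd_s(T_{j+1}g).
\end{equation}
The function $z:=e^{iks}\sum_{j=1}^N(2ik)^{-j}T_jg$ is smooth and supported in $\{|x|\le R,\ s\ge-R\}$. It decays exponentially as $s\to+\infty$, together with its derivatives, so it belongs to the domain of $H$. From \eqref{rec} and the identity $e^{-iks}(H-E)e^{iks}=\cP-2ik\pd_s$, we get
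\[
(H-E)z=-Ve^{iks}g+(2ik)^{-N}e^{iks}T_{N+1}'g.
\]
The function to be estimated is therefore $-(2ik)^{-N}(H-E)^{-1}(e^{iks}T'_{N+1}g)$. We have $\|e^{iks}T'_{N+1}g\|_{L^2(\R^3)}\le C\|g\|_{L^2(\R^2)}$ by \eqref{ell}, and $\|(H-E)^{-1}\|\le(\im E)^{-1}\le3|k|^{-1}$. This proves the result.
\end{proof}

\subsection{Scattering into infinitely many levels}
The next lemma rests on a positivity property of the third coefficient, of the same kind as in the Buslaev--Faddeev trace identities in dimension one.

\begin{lemma}\label{lem-scat}
If $V\neq0$, there is $j\in\{1,3\}$ such that $\Pi_nT_j(R)f\neq0$ for infinitely many $n$.
\end{lemma}

\begin{proof}
For $j\ge1$, the function $T_j(R)f$ has compact support, whereas a finite sum of Landau states is real-analytic. So it is enough to prove that $T_1(R)f$ and $T_3(R)f$ cannot both vanish.

Assume that $T_1(R)f=0$. Since $f\neq0$ on a dense set, we have $\int_\R V(\cdot,t)\dd t=0$. Hence $W(x,s):=\int_{-\infty}^sV(x,t)\dd t$ is compactly supported in $\{|s|<R\}$. Put $\phi_j:=T_jf$ and use \eqref{rec} with $m=\nu$. Then $\phi_1=Wf$, and $\pd_s\phi_2=\cP(Wf)$ is compactly supported in $\{|s|<R\}$ as well. Denoting by $\langle\cdot,\cdot\rangle$ the scalar product of $L^2(\R^2)$, and using $(L-\Lambda_\nu)f=0$, we obtain
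\[
\langle\phi_3(R),f\rangle=\int_{-R}^R\langle\cP\phi_2,f\rangle\dd s=\int_{-R}^R\langle\phi_2,\pd_s(Wf)\rangle\dd s=-\int_{-R}^R\langle\cP(Wf),Wf\rangle\dd s.
\]
As $W$ is real, an integration by parts gives
\[
\langle(L-\Lambda_\nu)(Wf),Wf\rangle=\int_{\R^2}|\nabla_xW|^2|f|^2\dd x.
\]
Further, $VW^2=\pd_s(W^3)/3$ has zero integral in $s$. It follows that
\[
\langle T_3(R)f,f\rangle=-\int_{\R^3}\big(|\nabla_xW|^2+V^2\big)|f|^2\dd x\dd s<0.\qedhere
\]
\end{proof}

\subsection{Probing the potentials with the new waves}
For a vector space $Y$, we denote by $Y[[h]]$ the space of formal power series in $h$ with coefficients in $Y$. We introduce the formal series of differential operators
\begin{equation}\label{defD}
D:=\sum_{j\ge0}h^jD_j,\qquad D_j:=T_{j+1,1}(R)-T_{j+1,2}(R).
\end{equation}

\begin{proposition}\label{prop-formal}
Assume \eqref{same} and $V_1\neq0$. Then there exist an infinite set $\cN\subset\N$ and non-zero series $g_n\in\cL_n[[h]]$, $n\in\cN$, such that $Dg_n=0$.
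\end{proposition}

\begin{proof}
Let $j_0$ be the integer given by Lemma \ref{lem-scat} for $V_1$, and let $\cN$ be the set of all $n\neq\nu$ such that $\Pi_nT_{j_0,1}(R)f\neq0$. Fix $n\in\cN$. We apply Proposition \ref{prop-new} with $\kappa=\tau+i$, where $\tau\to+\infty$ outside a countable set. We say that a function of $\kappa$ with values in a Banach space \emph{has an expansion} if it admits a complete asymptotic expansion in non-negative powers of $h=(2i\kappa)^{-1}$ in this limit. Constants may depend on $n$.

\smallskip
\noindent{\it Step 1: Expansion of $g^\pm$.}
For large $\tau$ we have $k_\nu=\kappa\big(1+(\Lambda_n-\Lambda_\nu)\kappa^{-2}\big)^{1/2}$. Hence $k_\nu-\kappa=O(h)$ and $(2ik_\nu)^{-1}=h+O(h^3)$ are convergent power series in $h$. Lemma \ref{lem-GO} thus applies both to $(m,k)=(n,\kappa)$ and to $(m,k)=(\nu,k_\nu)$. We insert its expansions in \eqref{defa} and \eqref{defM}, noting that all the exponentials are uniformly bounded on bounded intervals.

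In $a^+_{n,1}$ and $M^{+,+}$, the exponential factors are $e^{i(k_\nu-\kappa)t}$ and $1$. So both have an expansion, the latter in operator norm by \eqref{ell}, and $a^+_{n,1}=O(h)$. In $a^-_{n,1}$ and $M^{-,+}$, the factors are $e^{i(k_\nu+\kappa)t}$ and $e^{2i\kappa t}$. They multiply smooth compactly supported functions of $t$, so repeated integration by parts shows that $a^-_{n,1}$ and $M^{-,+}$ are $O(h^\infty)$. Moreover, \eqref{defU} shows that $U_{n,l}^-:\cL_n\to\sX$ is uniformly bounded, whence $M^{\pm,-}=O(1)$.

The system \eqref{system} now gives $g^\pm=O(h)$. Its second equation then yields $g^-=O(h^\infty)$, and the first one yields
\begin{equation}\label{gplus}
g^+=-(1+hM^{+,+})^{-1}a_{n,1}^++O(h^\infty).
\end{equation}
Therefore $g^+$ has an expansion, which we denote by $g_n\in\cL_n[[h]]$.

\smallskip
\noindent{\it Step 2: The series $g_n$ is non-zero.}
Otherwise, \eqref{gplus} gives $a_{n,1}^+=O(h^\infty)$. Put $S:=\R^2\times(R,R+1)$. By \eqref{pb}, we then have $\Pi_nu_1=e^{i\kappa s}a^+_{n,1}=O(h^\infty)$ in $L^2(S)$. Lemma \ref{lem-GO} implies that $\Pi_nT_{j,1}(s)f=0$ for all $j$ and all $s\in(R,R+1)$. Letting $s\to R$, we contradict the definition of $\cN$.

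\smallskip
\noindent{\it Step 3: The equation $Dg_n=0$.}
Since $g^-=O(h^\infty)$, identity \eqref{common} shows that
\[
e^{-i\kappa s}(U_{n,1}^+-U_{n,2}^+)g^+=O(h^\infty)\quad\text{in }L^2(S).
\]
By Lemma \ref{lem-GO} and \eqref{ell}, the left hand side has the expansion $\sum_{j\ge1}h^j(T_{j,1}-T_{j,2})g_n$. All the coefficients of this series thus vanish in $S$. They are smooth functions, so we may let $s\to R$, which gives $hDg_n=0$.
\end{proof}

\section{Preliminary results on formal series}\label{sec4}

Let $\cA$ be the set of formal series $P=\sum_{j\ge0}h^jP_j$, where $P_j$ is a differential operator of order at most $j$ with coefficients in $C^\infty(\R^2)$. A \emph{form} is a homogeneous polynomial in $\xi=(\xi_1,\xi_2)$. We say that $P\in\cA$ \emph{starts with the form $F$ in degree $j$} if $\sigma_m(P_m)=0$ for $m<j$ and $\sigma_j(P_j)=F$. The operators $P_m$ with $m<j$ need not vanish, and we have no information on their lower order terms.

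This section is devoted to the following result.

\begin{proposition}\label{prop-rigid}
Let $\cN\subset\N$ be infinite, and let $g_n\in\cL_n[[h]]$ be non-zero for each $n\in\cN$. Let $p\in\N$ and $\mu\in C_0^\infty(\R^2,\R)$. Assume that some $P\in\cA$ starts with the form $(\xi\cdot\nabla)^p\mu$ in degree $p$, and satisfies $Pg_n=0$ for all $n\in\cN$. Then $\mu=0$.
\end{proposition}

We denote by $\cO$ the ring of complex-valued real-analytic functions on $\R^2$. It is an integral domain, and so is $\cO[[h]]$. We also put
\[
F_m(x,\xi):=(\xi\cdot\nabla)^m\mu(x),\quad m\in\N.
\]

\subsection{Linear relations with analytic coefficients}
The coefficients of $P$ are merely smooth. We first derive equations for $\mu$ whose coefficients are analytic, and in which the lower order terms of $P$ no longer appear.

\begin{lemma}\label{lem-ell}
Under the assumptions of Proposition \ref{prop-rigid}, there exist an integer $j>3p$ and functions $\ell_\alpha\in\cO$, $|\alpha|=j$, not all zero, with the following property. If $\ell_x$ is the linear functional on forms of degree $j$ defined by $\ell_x(\xi^\alpha):=\ell_\alpha(x)$, then
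\begin{equation}\label{apolar}
\ell_x\big(\xi^\beta F_m(x,\cdot)\big)=0,\quad x\in\R^2,\ p\le m\le j,\ |\beta|=j-m.
\end{equation}
\end{lemma}

\begin{proof}
Pick a finite set $\cN'\subset\cN$ having more elements than there are multi-indices $\alpha\in\N^2$ with $|\alpha|\le3p$. Given $c_n\in\cO[[h]]$ for $n\in\cN'$, we set
\[
v_\alpha:=h^{|\alpha|}\sum_{n\in\cN'}c_n\,\pd^\alpha g_n\in\cO[[h]],\quad\alpha\in\N^2.
\]
Over an integral domain, a homogeneous linear system with more unknowns than equations has a non-trivial solution. Hence we can choose the $c_n$, not all zero, so that $v_\alpha=0$ for $|\alpha|\le3p$.

We claim that some $v_\alpha$ is non-zero. Choose $n_0\in\cN'$ and $x_0\in\R^2$ such that the series $c_{n_0}(x_0)\in\C[[h]]$ is non-zero. If all the $v_\alpha$ vanished, each coefficient of $\sum_nc_n(x_0)g_n$ would be a real-analytic function with zero Taylor series at $x_0$. This series would thus be zero. Applying $\Pi_{n_0}$, we would get $c_{n_0}(x_0)g_{n_0}=0$, which is impossible as both factors are non-zero.

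Let $N$ be the least integer such that the coefficient of $h^N$ in some $v_\alpha$ is not identically zero. For every $\alpha$, call this coefficient $\ell_\alpha\in\cO$. It vanishes if $|\alpha|>N$ or $|\alpha|\le3p$. So there is a largest $j$ such that $\ell_\alpha\neq0$ for some $|\alpha|=j$, and we have $j>3p$.

Now let $Q=\sum_m\sum_{|\alpha|\le m}h^mq_{m,\alpha}\pd^\alpha\in\cA$ annihilate all the $g_n$, and start with a form $F$ in degree $j$. Then
\[
0=\sum_{n\in\cN'}c_n\,Qg_n=\sum_m\sum_{|\alpha|\le m}h^{m-|\alpha|}q_{m,\alpha}v_\alpha.
\]
Each $v_\alpha$ is divisible by $h^N$, so the coefficient of $h^N$ in this identity is $\sum_\alpha q_{|\alpha|,\alpha}\ell_\alpha$. Here $q_{|\alpha|,\alpha}=0$ for $|\alpha|<j$, and $\ell_\alpha=0$ for $|\alpha|>j$. This leaves us with
\begin{equation}\label{kill}
\ell_x\big(F(x,\cdot)\big)=0,\quad x\in\R^2.
\end{equation}

It remains to produce enough series $Q$. Suppose that $Q\in\cA$ annihilates all the $g_n$ and starts with $F$ in some degree $m$. Then $h\pd_{x_1}Q$, $h\pd_{x_2}Q$ and $-\frac h2[L,Q]$ belong to $\cA$, the products being compositions of operators. They annihilate all the $g_n$, because $[L,Q]g_n=(L-\Lambda_n)Qg_n$. By \eqref{comm}, they start in degree $m+1$ with $\xi_1F$, $\xi_2F$ and $\xi\cdot\nabla_xF$, respectively. Applying these operations repeatedly to $P$, we reach every form $\xi^\beta F_m$ with $m\ge p$. Thus \eqref{apolar} follows from \eqref{kill}.
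\end{proof}

\subsection{A common factor}
The next step is Sylvester's apolarity argument for binary forms (see e.g.\ \cite{KR}), carried out with analytic parameters.

\begin{lemma}\label{lem-factor}
Under the assumptions of Proposition \ref{prop-rigid}, suppose that $\mu\neq0$. Then $p\ge1$, and there exist $\delta\in\cO\setminus\{0\}$ and a non-zero form $\Gamma(x,\xi)$ of positive degree, with coefficients in $\cO$, such that for all $x\in\R^2$ and $\xi\in\C^2$,
\begin{equation}\label{roots}
\delta(x)\neq0\ \text{ and }\ \Gamma(x,\xi)=0\quad\Longrightarrow\quad F_m(x,\xi)=0,\ \ p\le m\le2p.
\end{equation}
\end{lemma}

\begin{proof}
For $0\le m\le j$, let $K_m(x)$ be the space of the forms $F$ of degree $m$ such that $\ell_x(\xi^\beta F)=0$ whenever $|\beta|=j-m$. It is the kernel of a matrix $C_m(x)$ with $m+1$ columns and entries in $\cO$. By \eqref{apolar}, we have $F_m(x,\cdot)\in K_m(x)$ for $p\le m\le j$.

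Since $\mu$ is not a polynomial, $F_p(x,\cdot)\neq0$ for $x$ in some non-empty open set. The minors of size $p+1$ of $C_p$ vanish on this set, hence everywhere. Let $d\le p$ be the least integer such that $C_d$ has a non-trivial kernel over the fraction field of $\cO$. We have $d\ge1$, as the $\ell_\alpha$ are not all zero. Clearing denominators, we get a non-zero form $\Gamma$ of degree $d$, with coefficients in $\cO$, such that $\Gamma(x,\cdot)\in K_d(x)$ for all $x$. Let $\delta$ be the product of a non-zero coefficient of $\Gamma$ and of one non-zero minor of size $m+1$ of $C_m$, for each $m<d$.

Fix $x$ with $\delta(x)\neq0$, so that $\Gamma(x,\cdot)\neq0$ and $K_e(x)=\{0\}$ for $e<d$. Let $p\le m\le2p$. We may assume that $F_m(x,\cdot)\neq0$. Let $\Xi$ be the greatest common divisor of $F_m(x,\cdot)$ and $\Gamma(x,\cdot)$, and let $e$ be its degree. Two coprime binary forms of degrees $d_1$ and $d_2$ generate all the forms of degree at least $d_1+d_2-1$, because their resultant is non-zero. As $j>3p\ge m+d$, each multiple of $\Xi$ of degree $j$ is therefore the sum of a multiple of $F_m(x,\cdot)$ and a multiple of $\Gamma(x,\cdot)$. Hence $\Xi\in K_e(x)$, which forces $e=d$. This means that $\Gamma(x,\cdot)$ divides $F_m(x,\cdot)$.
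\end{proof}

\subsection{Functions that are polynomial along lines}
For $p=2$, condition \eqref{roots} is the one occurring in the Cayley--Salmon theorem on ruled surfaces, see \cite{Ka}. In the proof below, Case 1 adapts the classical proof of that theorem. Case 3 is an analogue of the fact that doubly ruled surfaces are algebraic.

\begin{lemma}\label{lem-ruled}
Let $p\ge1$ and $\mu\in C_0^\infty(\R^2,\R)$. Assume that \eqref{roots} holds for some $\delta\in\cO\setminus\{0\}$ and some non-zero form $\Gamma$ of positive degree with coefficients in $\cO$. Then $\mu=0$.
\end{lemma}

\begin{proof}
{\it Step 1: Reduction to simple roots.}
The forms $F_m$ have real coefficients. So we may multiply $\Gamma$ by the form with conjugate coefficients, and replace $\delta$ by $|\delta|^2$, in order to make both real. After a rotation, we may also assume that $\Gamma(\cdot,(0,1))\not\equiv0$. Then $\Gamma(x,(1,\lambda))$ is a polynomial of positive degree in $\lambda$. Let $\gamma(x,\lambda)$ be one of its irreducible factors over the fraction field of the ring of real-valued analytic functions on $\R^2$, with denominators cleared. We multiply $\delta$ by the leading coefficient of $\gamma$, by its discriminant, and by a common denominator of the coefficients of the complementary factor. None of these functions is identically zero.

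At each point where $\delta(x)\neq0$, the real polynomial $\gamma(x,\cdot)$ now has positive degree and simple roots. Each root $\lambda$ satisfies
\begin{equation}\label{roots2}
F_m\big(x,(1,\lambda)\big)=0,\quad p\le m\le2p.
\end{equation}

\smallskip
\noindent{\it Step 2: The function $\mu$ is piecewise algebraic.}
Let $\omega$ be a connected component of $\{\delta\neq0\}$. We prove that there is a non-zero polynomial $\Psi_\omega\in\C[x_1,x_2,y]$ such that
\begin{equation}\label{alg}
\Psi_\omega(x,\mu(x))=0,\quad x\in\omega.
\end{equation}
The roots of $\gamma$ are locally given by analytic functions $\lambda(x)$, which we call branches. They can be continued along any path in $\omega$, and the number of real roots is constant in $\omega$. To a branch $\lambda$ we attach the vector field $X:=\pd_{x_1}+\lambda\pd_{x_2}$. There are three cases.

\smallskip
\noindent{\it Case 1: $X\lambda\not\equiv0$ for some branch.}
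By continuation, there is such a branch near every point of $\omega$. Set
\[
\Phi_{m,r}(x):=\big((\pd_{x_1}+\zeta\pd_{x_2})^m\pd_{x_2}^r\mu\big)(x)\big|_{\zeta=\lambda(x)}.
\]
The chain rule gives
\[
X\Phi_{m,r}=\Phi_{m+1,r}+m\,(X\lambda)\,\Phi_{m-1,r+1},\quad m\ge1.
\]
By \eqref{roots2}, we have $\Phi_{m,0}=0$ for $p\le m\le2p$. On the dense open set where $X\lambda\neq0$, an induction on $r=0,\ldots,p$ then yields $\Phi_{m,r}=0$ for $p-r\le m\le2p-2r$. In particular $\Phi_{p-r,r}=0$ for $0\le r\le p$, so all the derivatives of $\mu$ of order $p$ vanish there. Thus $\mu$ is a polynomial in $\omega$, and \eqref{alg} holds.

\smallskip
\noindent{\it Case 2: $X\lambda\equiv0$ for all branches, and there are real roots.}
Let $x_0\in\omega$, and let $\lambda$ be a real branch near $x_0$. Put $\lambda_0:=\lambda(x_0)$ and $\xi_0:=(1,\lambda_0)$. Since $\lambda$ is constant along the integral curve of $X$ through $x_0$, this curve is a segment of the line $x_0+\R\xi_0$. The analytic function $t\mapsto\gamma(x_0+t\xi_0,\lambda_0)$ thus vanishes near $0$, hence on $\R$. On the other hand, $t\mapsto\delta(x_0+t\xi_0)$ has only isolated zeros. By \eqref{roots2} and continuity, the derivative of order $p$ of $t\mapsto\mu(x_0+t\xi_0)$ vanishes on $\R$. This function has compact support, so $\mu(x_0)=0$. Therefore \eqref{alg} holds with $\Psi_\omega=y$.

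\smallskip
\noindent{\it Case 3: $X\lambda\equiv0$ for all branches, and there is no real root.}
For $m=p$, identity \eqref{roots2} is a linear equation for $\mu$ with analytic coefficients and principal symbol $(\xi_1+\lambda(x)\xi_2)^p$. It is elliptic, so $\mu$ is real-analytic in $\omega$. Hence it suffices to prove \eqref{alg} near one point of $\omega$, which we take as the origin.

The roots come in conjugate pairs, so there are two branches with $\lambda(0)\neq\lambda^*(0)$. We extend $\lambda$, $\lambda^*$ and $\mu$ holomorphically to a ball $\mathscr B\subset\C^2$ centered at $0$. The equations $X\lambda=0$ and \eqref{roots2} persist in $\mathscr B$. They say that on the complex line through $x$ with slope $\lambda(x)$, intersected with $\mathscr B$, the function $\lambda$ is constant and $\mu$ is a polynomial in $x_1$ of degree less than $p$. The same is true with $\lambda^*$ in place of $\lambda$.

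For small $\eta\in\C$, put $\lambda_\eta:=\lambda(0,\eta)$, and let $\sD_\eta$ be the line $x_2=\eta+\lambda_\eta x_1$. On $\sD_\eta\cap\mathscr B$ we have $\mu=\pi_\eta(x_1)$, where $\pi_\eta$ is a polynomial. Two distinct lines $\sD_\eta$ cannot meet in $\mathscr B$, since they would have the same slope. The line through $x$ with slope $\zeta\neq\lambda_\eta$ meets $\sD_\eta$ at the point with first coordinate
\[
t_\eta(x,\zeta):=\frac{x_2-\zeta x_1-\eta}{\lambda_\eta-\zeta}.
\]
This point is close to $0$ when $x$, $\eta$ and $\zeta-\lambda^*(0)$ are small. We fix distinct small numbers $\eta_1,\ldots,\eta_p$, write $t_r:=t_{\eta_r}(x,\zeta)$, and define
\[
\Theta(x,\zeta):=\sum_{r=1}^p\pi_{\eta_r}(t_r)\prod_{r'\neq r}\frac{x_1-t_{r'}}{t_r-t_{r'}}.
\]
This is a rational function of $(x,\zeta)$. It is holomorphic near $(0,\lambda^*(0))$, where the $t_r$ are pairwise distinct. Lagrange interpolation along the line through $x$ with slope $\lambda^*(x)$ gives
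\begin{equation}\label{interp}
\mu(x)=\Theta\big(x,\lambda^*(x)\big)\quad\text{for $x$ near }0.
\end{equation}

If $\pd_\zeta\Theta\equiv0$, then $\mu$ is rational and \eqref{alg} holds. Suppose that $\pd_\zeta\Theta\not\equiv0$. The map $(t,\eta)\mapsto(t,\eta+\lambda_\eta t)$ is a local biholomorphism at $0$. Hence there are arbitrarily small $\eta$ for which the rational function
\[
\Upsilon(t,\zeta):=\Theta\big((t,\eta+\lambda_\eta t),\zeta\big)-\pi_\eta(t)
\]
really depends on $\zeta$, and so is non-zero. Fix such an $\eta$. For small $x$, we apply \eqref{interp} at the point where the line through $x$ with slope $\lambda^*(x)$ meets $\sD_\eta$. As $\lambda^*$ is constant on that line, we obtain
\[
\Upsilon\big(t_\eta(x,\lambda^*(x)),\lambda^*(x)\big)=0.
\]
The rational function $(x,\zeta)\mapsto\Upsilon(t_\eta(x,\zeta),\zeta)$ is non-zero, because $(x,\zeta)\mapsto(t_\eta(x,\zeta),\zeta)$ is a submersion. Thus $\lambda^*$ is algebraic over $\C(x_1,x_2)$. By \eqref{interp}, so is $\mu$, and this proves \eqref{alg}.

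\smallskip
\noindent{\it Step 3: Conclusion.}
Suppose that $\mu\neq0$. The set $\{\delta\neq0\}$ is semianalytic, and the connected components of a semianalytic set form a locally finite family, see \cite[Corollary 2.7]{BM}. So only finitely many components $\omega$ meet $\supp\mu$. Let $\Psi$ be the product of the corresponding polynomials $\Psi_\omega$, divided by the highest power of $y$ that divides this product. Then $\Psi(\cdot,0)$ is a non-zero polynomial. Moreover, since $\{\delta\neq0\}$ is dense, we have $\Psi(x,\mu(x))=0$ on the open set $\{\mu\neq0\}$.

Let $x_*$ be a boundary point of $\supp\mu$. It lies in the closure of $\{\mu\neq0\}$, so the Taylor series of $\Psi(x,\mu(x))$ at $x_*$ is zero. But $\mu$ vanishes to infinite order at $x_*$, so this series is also the Taylor series of $\Psi(\cdot,0)$. This is a contradiction.
\end{proof}

Proposition \ref{prop-rigid} follows at once from Lemmas \ref{lem-factor} and \ref{lem-ruled}.

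\section{Proof of Theorems \ref{Th1} and \ref{Th2}}\label{sec5}

We take $R$ so large that both potentials are supported in $B$, and we first show that
\begin{equation}\label{impl}
\eqref{same}\quad\Longrightarrow\quad V_1=V_2.
\end{equation}
Assume that \eqref{same} holds and that $V_1\neq V_2$. Exchanging the potentials if necessary, we may suppose that $V_1\neq0$. Consider the moments
\[
\mu_j(x):=\int_{-R}^R(R-t)^j(V_1-V_2)(x,t)\dd t,\quad j\in\N.
\]
They belong to $C_0^\infty(\R^2,\R)$, and they are not all zero, by the Weierstrass approximation theorem. Let $p$ be the least integer such that $\mu_p\neq0$. According to \eqref{symbol}, the series $D$ defined in \eqref{defD} belongs to $\cA$, and it starts in degree $p$ with the form $(\xi\cdot\nabla)^p\mu$, where $\mu:=(-2)^p\mu_p/p!$. By Proposition \ref{prop-formal}, it annihilates a non-zero element of $\cL_n[[h]]$ for infinitely many $n$. Proposition \ref{prop-rigid} then gives $\mu=0$, contrary to the choice of $p$. This proves \eqref{impl}.

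Next, for $E\in\C_+$, the difference $u_1(E)-u_2(E)$ solves $(H_0-E)w=0$ in the connected open set $\R^3\setminus\overline B$, and it is real-analytic there. Hence \eqref{same} holds as soon as this difference vanishes in some non-empty open subset of $\R^3\setminus\overline B$, for all $E\in\C_+$.

\subsection{Proof of Theorem \ref{Th1}}
Fix $m\in\N$. The set $I_m$ meets some interval $(\Lambda_n,\Lambda_{n+1})$ in a set of positive measure. By Theorem \ref{Th0}, the function $a_{m,1}^+-a_{m,2}^+$ extends meromorphically across this interval, so it vanishes identically in $\C_+$. As $m$ is arbitrary, \eqref{pb} shows that $u_1(E)=u_2(E)$ in $\{s>R\}$ for all $E\in\C_+$. Therefore \eqref{same} holds, and $V_1=V_2$ by \eqref{impl}. For the reflection amplitudes, we argue in the same way with $\{s<-R\}$ in place of $\{s>R\}$. \qed

\subsection{Proof of Theorem \ref{Th2}}
We may assume that $\Omega$ is bounded. By Theorem \ref{Th0}, the $L^2(\Omega)$-valued function $E\mapsto(u_1(E)-u_2(E))|_\Omega$ extends meromorphically across an interval $(\Lambda_n,\Lambda_{n+1})$ in which it vanishes on a set of positive measure. So it vanishes in $\C_+$. This gives \eqref{same}, and the result follows from \eqref{impl}. \qed

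\begin{thebibliography}{99}

\bibitem{Ar} S. Arians, \emph{Geometric approach to inverse scattering for hydrogen-like systems in a homogeneous magnetic field}, J. Math. Phys. {\bf 39} (1998).

\bibitem{AHS} J. Avron, I. Herbst, B. Simon, \emph{Schr\"odinger operators with magnetic fields. I. General interactions}, Duke Math. J. {\bf 45} (1978), 847--883.

\bibitem{BC} J. A. Barcel\'o, C. Castro, T. Luque, C. J. Mero\~no, A. Ruiz, M. C. Vilela, \emph{Uniqueness for the inverse fixed angle scattering problem}, arXiv:1811.03443.

\bibitem{BLM} A. Bayliss, Y. Li, C. S. Morawetz, \emph{Scattering by a potential using hyperbolic methods}, Math. Comp. {\bf 52} (1989), 321--338.

\bibitem{BM} E. Bierstone, P. D. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES {\bf 67} (1988), 5--42.

\bibitem{BBR} J.-F. Bony, V. Bruneau, G. Raikov, \emph{Resonances and spectral shift function near the Landau levels}, Ann. Inst. Fourier {\bf 57} (2007), 629--671.

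\bibitem{En} V. Enss, \emph{A new look at the multidimensional inverse scattering problem}, arXiv:math-ph/9808002.

\bibitem{EW} V. Enss, R. Weder, \emph{The geometrical approach to multidimensional inverse scattering}, J. Math. Phys. {\bf 36} (1995), 3902--3921.

\bibitem{ERY} G. Eskin, J. Ralston, M. Yamamoto, \emph{Inverse scattering for gratings and wave guides}, arXiv:0704.2274.

\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, Berlin, 1990.

\bibitem{IKL} H. Isozaki, Y. Kurylev, M. Lassas, \emph{Forward and inverse scattering on manifolds with asymptotically cylindrical ends}, J. Funct. Anal. {\bf 258} (2010), 2060--2118.

\bibitem{Ka} N. H. Katz, \emph{The flecnode polynomial: a central object in incidence geometry}, Proceedings of the International Congress of Mathematicians, Seoul, 2014.

\bibitem{KR} J. P. S. Kung, G.-C. Rota, \emph{The invariant theory of binary forms}, Bull. Amer. Math. Soc. {\bf 10} (1984), 27--85.

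\bibitem{MPS} C. J. Mero\~no, L. Potenciano-Machado, M. Salo, \emph{The fixed angle scattering problem with a first order perturbation}, arXiv:2009.13315.

\bibitem{RS1} Rakesh, M. Salo, \emph{The fixed angle scattering problem and wave equation inverse problems with two measurements}, Inverse Problems {\bf 36} (2020), 035005.

\bibitem{RS2} Rakesh, M. Salo, \emph{Fixed angle inverse scattering for almost symmetric or controlled perturbations}, SIAM J. Math. Anal. {\bf 52} (2020), 5467--5499.

\bibitem{St} P. Stefanov, \emph{Generic uniqueness for two inverse problems in potential scattering}, Comm. Partial Differential Equations {\bf 17} (1992), 55--68.

\end{thebibliography}

\end{document}
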